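\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PU}{\mathrm{PU}}

\begin{document}

\title[A ball quotient of dimension four with a fibration]
{A compact ball quotient of dimension four \\ fibred over a hyperbolic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a cocompact lattice in $\PU(4,1)$ which surjects onto the
$(2,5,10)$ triangle group. The lattice is therefore large, and there is a
smooth compact quotient of the complex $4$-ball which fibres over a curve of
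genus at least two. The quotient of the ball by the lattice is an explicit
toric fourfold, branched along two divisors. We prove this by determining the
singularities of the branch divisor and verifying equality in the orbifold
Miyaoka--Yau inequality.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about a lattice in a simple Lie group of rank one is whether
it is \emph{large}, that is, whether a subgroup of finite index surjects onto
a non-abelian free group. For a cocompact lattice $\Gamma\subset\PU(n,1)$ this
amounts to asking whether a finite cover of the ball quotient $\BB^n/\Gamma$
maps holomorphically onto a curve of genus at least two;
cf.~\cite[Chapter~2]{ABCKT}. In this paper we construct a large cocompact
lattice in $\PU(4,1)$.

The real hyperbolic case is much better understood. Lubotzky~\cite{Lubotzky}
found large lattices in $\mathrm{SO}(n,1)$ for every $n$, and Agol~\cite{Agol}
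proved that the fundamental group of every closed hyperbolic $3$-manifold is
large. Both arguments rest on real hypersurfaces, and Lubotzky's on totally
geodesic ones, which $\BB^n$ does not have for $n\ge2$. Kazhdan~\cite{Kazhdan}
constructed compact ball quotients with positive first Betti number in every
dimension, but holomorphic $1$-forms alone do not give a fibration.

There are examples in low dimension. Livn\'e~\cite{Livne} constructed compact
quotients of $\BB^2$ fibred over curves of genus at least two. His fibrations
can be seen as forgetful maps between the moduli spaces of weighted points on
a line studied by Deligne and Mostow~\cite{DM}. Deraux~\cite{Deraux-forgetful}
classified the forgetful maps which are maps of orbifolds and found examples
whose source has dimension three, where his list of compact examples ends. On
the other hand, Koziarz and Mok~\cite{Koziarz-Mok} proved that a holomorphic
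map from a compact ball quotient onto one of smaller positive dimension is
never a submersion. As far as we know, it has been open whether there is a
large lattice in $\PU(n,1)$ for any $n\ge4$. Our main result is:

\begin{maintheorem}[Theorem~\ref{thm:triangle} and Corollary~\ref{cor:large}]
There is a cocompact lattice $\Gamma\subset\PU(4,1)$ which surjects onto the
$(2,5,10)$ triangle group. In particular $\Gamma$ is large, and there is a
smooth compact quotient of $\BB^4$ with a surjective holomorphic map, with
connected fibres, onto a curve of genus at least two.
\end{maintheorem}

It follows that $\Gamma$ has subgroups of arbitrarily large finite index whose
first Betti numbers grow linearly with the index; Corollary~\ref{cor:large}.
We prove nothing for $n\ge5$. We also do not decide whether $\Gamma$ is
arithmetic. Its covolume strongly suggests that it is;
see Section~\ref{sec:remarks}.

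We construct the quotient $\BB^4/\Gamma$ rather than the group. It is a toric
fourfold $X$ parametrizing pairs $(A,B)$ of polynomials of degrees at most $3$
and $1$, and the fibration is given by $A(0)^2/B(0)^5$. The branch divisor has
two components. One is a fibre, with branching order $10$. The other, with
order $2$, consists of the pairs for which the curve $t\mapsto(B(t),A(t))$ is
tangent to $y^2=x^5$. We prove that the resulting pair $(X,\Delta)$ is klt;
Theorem~\ref{thm:klt}. We then show that $K_X+\Delta$ is ample and that the
Miyaoka--Yau inequality is an equality; Theorem~\ref{thm:chern}. The classes
needed for this are quadratic forms in two variables, and we find them by
restricting to three one-parameter subgroups of a torus;
Proposition~\ref{prop:classes}.

The method of recognizing ball quotients from the Chern numbers of a branched
cover is due to Hirzebruch~\cite{Hirzebruch}; see also
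Barthel--Hirzebruch--H\"ofer~\cite{BHH} and Deraux~\cite{Deraux-abelian}. We
use it in the form proved by Claudon, Graf and Guenancia~\cite{CGG}. The
polynomial $A^2-B^5$ is an analogue of the discriminant of a Weierstrass
equation, and our example is modelled on the ball quotient of rational
elliptic surfaces of Heckman and Looijenga~\cite{HL}. The link between the
cusp $y^2=x^5$ and the reflection groups $I_2(5)$, $H_3$, $H_4$ is known in
singularity theory; cf.~Shcherbak~\cite{Shcherbak}. Couwenberg, Heckman and
Looijenga~\cite{CHL} obtained ball quotients of dimension three from $H_4$.

\subsection*{Notations}

We work over $\C$. The unit ball in $\C^n$ is $\BB^n$. The $(2,5,10)$ triangle
group is the Fuchsian group
$\Lambda=\langle x,y,z\mid x^2=y^5=z^{10}=xyz=1\rangle$. For klt pairs we
follow Koll\'ar--Mori~\cite{KM}. A boundary has \emph{standard coefficients}
if they are of the form $1-1/m$ with $m\ge2$ an integer. A subvariety which is
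invariant under a torus, its image in the quotient, and its class are denoted
by the same letter. For equivariant classes see Edidin--Graham~\cite{EG}.

\section{A toric fourfold with a branch divisor}\label{sec:pair}

In this section we define the pair $(X,\Delta)$ and the fibration
$f\colon X\to\PP^1$, and we state the two properties of the pair from which
the main theorem follows.

\subsection{A toric fourfold $X$}

Let $V\cong\C^6$ be the space of pairs $(A,B)$ of polynomials
\[
A=a_0+a_1t+a_2t^2+a_3t^3,\qquad B=b_0+b_1t.
\]
The group of translations of the variable $t$ acts on $V$, and so does the
torus $T=(\C^*)^2$ by
\[
(\lambda,\mu)\cdot(A,B)=\bigl(\lambda^5A(\mu t),\,\lambda^2B(\mu t)\bigr).
\]
We write $h$ and $u$ additively for the characters $\lambda$ and $\mu$. Then
$a_i$ has weight $5h+iu$ and $b_i$ has weight $2h+iu$. Put
\[
W=\{(a_1,a_2,a_3,b_1)\ne0\}\subset V,\qquad
U=\{(a_0,b_0)\ne0\}\subset W,\qquad X=U/T.
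\]
The set $W$ is invariant under translations.

The weights of $a_0,b_0$ have slope $0$, and those of $a_1,a_2,b_1,a_3$ have
slopes $\frac15,\frac25,\frac12,\frac35$. So $U$ is both the stable and the
semistable locus for every character in the interior of the cone spanned by
$h$ and $5h+u$. Hence $X$ is a projective simplicial toric fourfold on which
these characters define ample classes; cf.~\cite[Chapter~14]{CLS}. Since $a_0$
and $b_0$ have no common zero on $U$, we have $h^2=0$ in the rational
cohomology of $X$.

Any four of the six weights generate the character group of $T$, except the
weights of $a_0,\dots,a_3$, which generate a subgroup of index $5$. Thus $T$
acts freely on $U$ outside $\{B=0\}$ and a subset of codimension three. The
Euler sequence gives the Chern classes of $X$, regarded as an orbifold:
\begin{equation}\label{eq:chernX}
K_X=-24h-7u,\qquad c_2(X)=17u^2+136hu.
\end{equation}

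The function $a_0^2/b_0^5$ defines a surjective morphism
$f\colon X\to\PP^1$. The preimage in $U$ of a fibre is the product of
$\C^4\setminus\{0\}$ and one $T$-orbit in $\C^2\setminus\{0\}$, so the fibres
are connected. With $F=\{a_0^2=b_0^5\}$ we have equalities of Weil divisors
\begin{equation}\label{eq:fibres}
f^*(0)=2\{a_0=0\},\qquad f^*(\infty)=5\{b_0=0\},\qquad f^*(1)=F.
\end{equation}

\subsection{The branch divisor $\Delta$}

Consider the equations
\begin{equation}\label{eq:tangency}
B(t)=s^2,\qquad A(t)=s^5,\qquad 2A'(t)=5s^3b_1
\end{equation}
for $((A,B),t,s)\in W\times\C^2$. They can be solved for $b_0,a_0,a_1$, so
they define an irreducible variety of dimension five. They imply that $t$ is a
multiple root of
\[
C=A^2-B^5.
\]
The polynomial $C$ is nonzero at every point of $W$, because $B^5$ is a square
only if $B$ is constant. Hence the closure of the projection of this variety
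is an irreducible divisor $D\subset W$. It is invariant under $T$ and under
translations. On $X$ we put
\[
\Delta=\frac12D+\frac9{10}F.
\]

The following two theorems are proved in Section~\ref{sec:chern}.

\begin{theorem}\label{thm:klt}
The pair $(X,\Delta)$ is klt.
\end{theorem}

A klt pair with standard coefficients is an orbifold outside a subset of
codimension three. The intersection number of its orbifold second Chern class
$\widetilde c_2(X,\Delta)$ with ample classes is computed by restricting the
orbifold tangent bundle to a general complete intersection surface;
cf.~\cite{CGG}.

\begin{theorem}\label{thm:chern}
We have $K_X+\Delta=\frac12(15h+u)$. This class is ample, and
\[
10\,\widetilde c_2(X,\Delta)\cdot(K_X+\Delta)^2=4\,(K_X+\Delta)^4.
\]
\end{theorem}

\section{Ball quotients with a fibration}\label{sec:main}

In this section we deduce the main theorem from Theorems~\ref{thm:klt}
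and~\ref{thm:chern}. We use the following extension of Yau's uniformization
theorem.

\begin{theorem}[Claudon--Graf--Guenancia~\cite{CGG}]\label{thm:CGG}
Let $(M,\Theta)$ be a projective klt pair of dimension $n$ with standard
coefficients. Suppose that $K_M+\Theta$ is ample and that
\[
2(n+1)\,\widetilde c_2(M,\Theta)\cdot(K_M+\Theta)^{n-2}=n\,(K_M+\Theta)^n.
\]
Then there is a finite Galois cover $Y\to M$ with branch divisor $\Theta$ such
that $Y$ is a projective manifold whose universal cover is $\BB^n$.
\end{theorem}

Here the condition on the branch divisor means that the ramification index is
$m$ over a component of $\Theta$ with coefficient $1-1/m$, and is $1$ over
every other prime divisor.

\begin{theorem}\label{thm:triangle}
There is a cocompact lattice $\Gamma\subset\PU(4,1)$ such that
$\BB^4/\Gamma\cong X$ and the quotient map has branch divisor $\Delta$. The
fibration $f$ induces a surjective homomorphism
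$\rho\colon\Gamma\to\Lambda$.
\end{theorem}

\begin{proof}
By Theorems~\ref{thm:klt} and~\ref{thm:chern} we may apply
Theorem~\ref{thm:CGG} to $(X,\Delta)$. Let $\Gamma$ be the group of all lifts
to $\BB^4$ of the deck transformations of $Y\to X$. It contains $\pi_1(Y)$
with finite index, and the first assertion follows.

Let $g\colon\BB^4\to\PP^1$ be the composition of the quotient map and $f$. By
\eqref{eq:fibres}, the divisors $g^*(0)$, $g^*(\infty)$, $g^*(1)$ are
divisible by $2$, $5$, $10$, respectively. Since
$\frac12+\frac15+\frac1{10}<1$, the group $\Lambda$ acts on $\BB^1$ with a
quotient map $q\colon\BB^1\to\PP^1$ which is branched over $0,\infty,1$ with
exactly these orders. A holomorphic germ on a manifold whose divisor is
divisible by $m$ is an $m$-th power. So $g$ lifts through $q$ near every point
of $\BB^4$. As $g$ is not constant, two lifts on a connected open set differ
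by a unique element of $\Lambda$. Since $\BB^4$ is simply connected, there is
a global lift $\widetilde g\colon\BB^4\to\BB^1$, and the rule
$\widetilde g\circ\gamma=\rho(\gamma)\circ\widetilde g$ defines a homomorphism
$\rho\colon\Gamma\to\Lambda$.

Now $f$ factors as $X\to\BB^1/\rho(\Gamma)\to\BB^1/\Lambda$. The first map is
surjective, because it is not constant and $X$ is compact. The fibres of $f$
are connected, so the second map is injective. Therefore
$\rho(\Gamma)=\Lambda$.
\end{proof}

\begin{corollary}\label{cor:large}
There is a torsion-free subgroup $\Gamma_1\subset\Gamma$ of finite index such
that $\BB^4/\Gamma_1$ maps holomorphically, with connected fibres, onto a
curve of genus at least two. The group $\Gamma_1$ surjects onto a free group
of rank two, and for every $d\ge1$ it has a subgroup of index $d$ with first
Betti number at least $2d+2$.
\end{corollary}

\begin{proof}
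Choose a torsion-free subgroup $\Lambda_0\subset\Lambda$ of finite index, and
put $\Gamma_1=\pi_1(Y)\cap\rho^{-1}(\Lambda_0)$. Then
$\Lambda_1=\rho(\Gamma_1)$ is torsion-free of finite index in $\Lambda$, so
$\BB^1/\Lambda_1$ is a compact curve of genus at least two. The Stein
factorization of $\BB^4/\Gamma_1\to\BB^1/\Lambda_1$ gives the required map.
The last two assertions hold for the surface group $\Lambda_1$, hence also for
$\Gamma_1$.
\end{proof}

\section{The singularities of the branch divisor}\label{sec:sing}

In this section we describe $D$ and $F$ locally, outside a subset
$E\subset W$ of codimension three. We then study two slices which meet $E$.

\subsection{Local equations}\label{subsec:local}

We regard $C$ as a binary form of degree six, so that it has six roots in
$\PP^1$. Fix a point $p=(A,B)\in W$. The germ of $D$ at $p$ is a union of
germs $D_\tau$, one for each multiple root $\tau\in\PP^1$ of $C$. Here
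$D_\tau$ is the closure of the set of nearby pairs for which
\eqref{eq:tangency} has a solution with $t$ near $\tau$.

If $\tau\in\C$ and $A(\tau)=B(\tau)=0$ but $A'(\tau)\ne0$, then $D_\tau$ is
empty. The point $\infty$ is a multiple root if and only if $a_3=b_1=0$. So
there remain five types of multiple roots:
\begin{itemize}
\item[(a)] $\tau\in\C$ and $B(\tau)\ne0$;
\item[(b)] $\tau\in\C$, $A(\tau)=A'(\tau)=B(\tau)=0$, and $A''(\tau)\ne0$;
\item[(c)] $\tau=\infty$ and $a_2\ne0$;
\item[(d)] $\tau\in\C$, $A=a_3(t-\tau)^3$, and $B=b_1(t-\tau)$;
\item[(e)] $\tau=\infty$ and $a_2=0$.
\end{itemize}
Let $E\subset W$ be the set of points at which (d) or (e) occurs. It has
codimension three. For each of the other three types we give an equation of
$D_\tau$ in terms of certain functions near $p$, which we call the
\emph{parameters} of $\tau$. A tangent vector at $p$ is written
$(\delta A,\delta B)$.

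\subsubsection*{Type (a)}
Let $k$ be the multiplicity of $\tau$. Near $(p,\tau)$ choose the branch
$s=\sqrt B$ for which $A-s^5$ vanishes at $(p,\tau)$. By Weierstrass
preparation,
\begin{equation}\label{eq:prep}
A-s^5=(\text{unit})\cdot\bigl((t-c)^k+e_2(t-c)^{k-2}+\dots+e_k\bigr),
\end{equation}
where $c,e_2,\dots,e_k$ are functions near $p$. The equations
\eqref{eq:tangency} say that $t$ is a multiple root of $A-s^5$. So $D_\tau$ is
defined by the discriminant of $z^k+e_2z^{k-2}+\dots+e_k$. The parameters are
$e_2,\dots,e_k$. On vectors with $\delta B=0$, their differentials span the
same space as the first $k-1$ Taylor coefficients of $\delta A$ at $\tau$.

\subsubsection*{Type (b)}
Let $c$ be the critical point of $A$ near $\tau$, and put $\alpha_0=A(c)$ and
$\beta=B(c)$. Then $\alpha_0,\beta,c,A''(c),a_3,b_1$ are local coordinates at
$p$. The last equation of \eqref{eq:tangency} has a unique solution
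$t=c+O(s^3)$ near $\tau$, which does not depend on $\alpha_0,\beta$. The other
two equations become
\[
\beta=s^2+O(s^3),\qquad\alpha_0=s^5+O(s^6).
\]
After a change of the variable $s$ they read $\beta=s^2$ and
$\alpha_0=s^5v(s^2)+s^6w(s^2)$, where $v(0)=1$ and $v,w$ depend
holomorphically on the other four coordinates. Put
$\alpha=(\alpha_0-\beta^3w(\beta))/v(\beta)$. Then
\[
D_\tau=\{\alpha^2=\beta^5\}.
\]
The parameters are $\alpha$ and $\beta$. Their differentials at $p$ are
$\delta A(\tau)$ and $\delta B(\tau)-b_1\,\delta A'(\tau)/A''(\tau)$.

\subsubsection*{Type (c)}
With $r=1/t$ we have $r^6C=\widetilde A^2-r\widetilde B^5$, where
$\widetilde A=a_3+a_2r+a_1r^2+a_0r^3$ and $\widetilde B=b_1+b_0r$. Since
$a_2\ne0$, we may use $z=\widetilde A$ as a coordinate near $r=0$, and then
$r=(z-a_3)v(z)$ for a unit $v$. Put $G(z)=r\widetilde B^5$, and let $\eta$ be
the value of $\widetilde B$ at $z=0$. Then $G(0)=-a_3v(0)\eta^5$, and $G'(0)$
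is divisible by $\eta^4$. The function $z^2-G(z)$ has a unique critical point
near $0$, which is nondegenerate, and its critical value is congruent to
$-G(0)$ modulo $G'(0)^2$. So the critical value is $\eta^5\gamma$, where
\[
\gamma\equiv a_3v(0)\pmod{\eta^3}.
\]
If $\eta=0$, the double root is $z=0$. It lies at $t=\infty$ or is a simple
root of $A$ at which $B$ vanishes, so it does not solve \eqref{eq:tangency}.
If $\gamma=0$ and $\eta\ne0$, then $r\widetilde B\ne0$ at the double root, and
it does solve \eqref{eq:tangency}. Since $d\gamma$ and $d\eta$ are independent
at $p$, we get
\[
D_\infty=\{\gamma=0\}.
\]
The parameter is $\gamma$. Its differential at $p$ is a nonzero multiple of
$\delta a_3$.

\begin{lemma}\label{lem:independent}
Let $p\in W\setminus E$. The parameters of all the multiple roots of types
{\rm(a)}, {\rm(b)}, {\rm(c)}, taken together, have linearly independent
differentials at $p$.
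\end{lemma}

\begin{proof}
Suppose first that $B=0$. Then there is no root of type (a), and there is at
most one of each of the types (b) and (c). The differentials are among
$\delta A(\tau)$, $\delta B(\tau)$, $\delta a_3$, which are independent.

Suppose that $B\ne0$, so that $b_1\ne0$ if type (b) occurs. We take
$\delta B=0$ and regard $\delta A$ as a binary cubic form. The differentials
of the parameters of $\tau$ span the same space as the first $n_\tau$ Taylor
coefficients of $\delta A$ at $\tau$, where $n_\tau=k-1,2,1$ for the three
types. It is enough to show that $\sum n_\tau\le4$. The multiplicities of
these roots are $k,4,2$, and they add up to at most $6$. So the inequality can
only fail for a root of type (a) with $k=6$.

If $b_1=0$, then $s$ is constant and $k\le3$. If $b_1\ne0$, then
$t=(s^2-b_0)/b_1$, and $A-s^5$ is a polynomial in $s$ of degree at most six
with no linear term. Such a polynomial has no nonzero root of multiplicity
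six.
\end{proof}

\begin{proposition}\label{prop:orbifold}
Near a point of $W\setminus E$, the pair $(W,\frac12D)$ is the quotient of
$\C^6$ by a finite reflection group, with its branch divisor. The same holds
for $(U,\frac12D+\frac9{10}F)$ near a point of $U\setminus E$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:independent}, the parameters are part of a coordinate
system. In these coordinates $D_\tau$ is the discriminant of the symmetric
group $S_k$, of the dihedral group of order $10$, or of $\Z/2\Z$, according to
the type. The product of these groups gives the first assertion.

A point of $U$ lies on $F$ if and only if $C(0)=0$, and then $B(0)\ne0$. Let
$k\ge1$ be the multiplicity of the root $0$, and use \eqref{eq:prep} at this
root. The vector field of translations annihilates the differentials at $p$ of
all the parameters, but not $dc$. So $c$ can be added to the coordinates. In
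other words, the elementary symmetric functions of the $k$ roots
$t_1,\dots,t_k$ near $0$ are coordinates, independent of the parameters of the
other roots. We have $F=\{t_1\cdots t_k=0\}$. Putting $t_i=z_i^{10}$, we
replace the factor $S_k$ by the reflection group $(\Z/10\Z)^k\rtimes S_k$.
\end{proof}

For $\mu=1,2,4$, let $Z_\mu\subset W$ be the closure of the set of points at
which $D$ is locally the product of $\C^4$ and the plane curve
$y^2=x^{\mu+1}$. By the local equations, these are all the components of
codimension two of the singular locus of $D$. At a general point of $Z_1$ two
smooth germs $D_\tau$ cross. A general point of $Z_2$ has a triple root of
type (a), and a general point of $Z_4$ has a root of type (b).

In $U$, the divisors $D$ and $F$ are simply tangent along
$Z''=\{C(0)=C'(0)=0\}$: at its general point they are $\{e_2=0\}$ and
$\{c^2+e_2=0\}$. They are transverse at a general point of every other
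component of their intersection. We denote the union of these other components
by $Z'$. The two equations of $Z''$ have weights $10h$ and $10h+u$, and they
have independent differentials because $a_0\ne0$ on $F$. Therefore on $X$
\begin{equation}\label{eq:DF}
Z''=10hu,\qquad D\cdot F=Z'+2Z''.
\end{equation}

\subsection{Two slices}

We specify a one-parameter subgroup of $T$ by the values of $(h,u)$ on it.
Consider the following affine subspaces of $W$.
\begin{align*}
\Sigma_1&=\{A=a_0+a_1t+a_2t^2,\ B=t\}, & (h,u)&=(1,-2),\\
\Sigma_2&=\{A=t+a_2t^2+a_3t^3,\ B=b_1t\}, & (h,u)&=(-1,5).
\end{align*}
Each is invariant under the subgroup shown. The coordinates $(a_0,a_1,a_2)$ on
$\Sigma_1$ have weights $(5,3,1)$, and the coordinates $(a_2,a_3,b_1)$ on
$\Sigma_2$ have weights $(5,10,3)$. Each slice meets $E$ only at its origin.

\begin{lemma}\label{lem:slices}
At every point of $\Sigma_i$ other than the origin, the parameters restrict to
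functions on $\Sigma_i$ with independent differentials. Away from the origin
the following holds.
\begin{enumerate}
\item Each of $Z_1,Z_2,Z_4$ meets $\Sigma_1$ in a reduced complete
intersection curve with equations of weights $3$ and $5$.
\item $D$ meets $\Sigma_2$ in a reduced surface with an equation of weight
$30$, and $Z_1$ does not meet $\Sigma_2$. The varieties $Z_2$ and $Z_4$ meet
$\Sigma_2$ in reduced complete intersection curves with equations of weights
$(10,15)$ and $(3,10)$, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Sigma_1$ the point $\infty$ is a simple root. Type (b) occurs exactly on
$\{a_0=a_1=0\}$. The roots of type (a) correspond to the nonzero multiple
roots of
\[
P(s)=s^5-a_2s^4-a_1s^2-a_0.
\]
This polynomial has no linear term, so it has no nonzero root of multiplicity
five. The count in Lemma~\ref{lem:independent} now gives $\sum n_\tau\le3$.
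Since $\delta A$ ranges over all quadratic polynomials, the differentials are
independent on $\Sigma_1$. A point with three parameters would be isolated
among points of the same kind, which is impossible because of the action of
$\C^*$. So $\Sigma_1$ meets the $Z_\mu$ only at points with two parameters,
and it meets them transversally.

Using that $P$ has no terms in $s$ and $s^3$, we find that the polynomials
with a nonzero triple root, or with two nonzero double roots, are
\[
(s-\sigma)^3\bigl(s^2+\tfrac98\sigma s+\tfrac38\sigma^2\bigr),\qquad
(s^2+\sigma s-\sigma^2)^2\bigl(s+\tfrac12\sigma\bigr),\qquad\sigma\in\C^*.
\]
Each of the three curves is thus one orbit on which $a_2\ne0$. It has
equations $a_1=\kappa a_2^3$ and $a_0=\kappa'a_2^5$ for some constants
$\kappa,\kappa'$. This proves (1).

Now consider a point of $\Sigma_2$ with $b_1\ne0$. Only type (a) can occur.
Put $1/t=y^2$ and choose $\nu$ with $\nu^2=b_1^5$. Then $y^{12}C=Q(y)Q(-y)$,
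where
\[
Q(y)=y^4+a_2y^2+\nu y+a_3.
\]
The roots of type (a) correspond to the multiple roots of $Q$. Since $Q$ has
no cubic term and $\nu\ne0$, it is not a square. So there is at most one
multiple root, and its multiplicity is at most three. In particular the point
is not in $Z_1$. The parameters are independent on $\Sigma_2$, because
$\delta A$ ranges over $t^2$ times the linear polynomials and $\tau\ne0$. A
triple root occurs when $Q=(y-\sigma)^3(y+3\sigma)$, that is, when
\[
12a_3+a_2^2=0,\qquad 27b_1^5+8a_2^3=0.
\]

If $b_1=0$, then type (b) occurs when $a_2^2=4a_3$, type (c) occurs when
$a_3=0$, and the point is not in $D$ otherwise. The differentials are
$\delta A(\tau),\delta B(\tau)$ with $\tau\ne0$ in the first case, and
$\delta a_3$ in the second. They are independent on $\Sigma_2$. The curve
$Z_4\cap\Sigma_2$ is $\{b_1=a_2^2-4a_3=0\}$.

Finally $D\cap\Sigma_2$ is defined by the discriminant of $Q$, which is a
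polynomial of weight $30$ in $a_2,a_3,b_1$. It is reduced and not divisible by
$b_1$, since it is a cubic in $a_3$ with constant leading coefficient and
generically distinct roots.
\end{proof}

\section{The Miyaoka--Yau equality}\label{sec:chern}

In this section we prove Theorems~\ref{thm:klt} and~\ref{thm:chern}. The
complement of $W$ in $V$ has codimension four. So in degrees at most two the
$T$-equivariant Chow ring of $W$ agrees with $\Z[h,u]$. We first compute in
this ring, where the relation $h^2=0$ is not imposed.

\begin{proposition}\label{prop:classes}
The equivariant classes of $D$ and of its singular strata are
\begin{align*}
D&=45h+15u, & Z_1&=325h^2+215hu+30u^2,\\
Z_2&=225h^2+165hu+30u^2, & Z_4&=65h^2+37hu+6u^2.
\end{align*}
\end{proposition}

\begin{proof}
Restricting a class to a one-parameter subgroup means evaluating the
polynomial at the corresponding point $(h,u)$. The value can be computed on
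any invariant affine subspace, or at any fixed point.

On $\Sigma_1$ and $\Sigma_2$ we may remove the origin, which has codimension
three. The class of a complete intersection is the product of the weights of
its equations. So Lemma~\ref{lem:slices} gives the first two rows of the table
\[
\begin{array}{c|cccc}
(h,u) & D & Z_1 & Z_2 & Z_4\\ \hline
(1,-2) & & 15 & 15 & 15\\
(-1,5) & 30 & 0 & 150 & 30\\
(2,-5) & 15 & -100 & 0 & 40
\end{array}
\]

For the last row we use the point $(A,B)=(t^2,0)$. It is fixed by the subgroup
$(2,-5)$, for which $a_0,b_0,a_3$ have weights $10,4,-5$. It has a root of
type (b) at $0$ and a root of type (c) at $\infty$. By
Lemma~\ref{lem:independent}, near this point $Z_2$ is empty and
\[
D=\{(\alpha^2-\beta^5)\gamma=0\},\qquad
Z_1=\{\alpha^2-\beta^5=\gamma=0\},\qquad Z_4=\{\alpha=\beta=0\}.
\]
The linear parts of $\alpha,\beta,\gamma$ are $a_0,b_0,a_3$. So the tangent
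cones of $D,Z_1,Z_4$ have ideals $(a_0^2a_3)$, $(a_0^2,a_3)$, $(a_0,b_0)$. At
a fixed point, a cycle and its tangent cone have the same equivariant class.
This gives the values $20-5$, $20\cdot(-5)$ and $10\cdot4$.

The three points $(h,u)$ are pairwise non-proportional. Hence the table
determines one linear form and three quadratic forms, and those in the
statement have the required values.
\end{proof}

We recall a standard criterion. Let $\C^*$ act on $\C^r$ with positive weights
$w_1,\dots,w_r$, and let $D_0$ be defined by a polynomial of weight $d$.
Suppose that $(\C^r,\frac12D_0)$ is klt away from the origin and that
\begin{equation}\label{eq:cone}
w_1+\dots+w_r>d/2.
\end{equation}
Then $(\C^r,\frac12D_0)$ is klt. Indeed, the exceptional divisor of the
weighted blow-up has log discrepancy $\sum w_i-d/2$. In the orbifold charts of
the blow-up, this divisor is a coordinate hyperplane, and the strict transform
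of $D_0$ is a product in the transverse direction.

\begin{proof}[Proof of Theorem~\ref{thm:klt}]
We first show that $(W,\frac12D)$ is klt. By Proposition~\ref{prop:orbifold},
its non-klt locus $N$ is contained in $E$. It is closed, and invariant under
$T$ and translations.

By the first assertion of Lemma~\ref{lem:slices}, the pairs
$(\Sigma_i,\frac12D|_{\Sigma_i})$ are locally quotients by reflection groups
away from the origin. By Proposition~\ref{prop:classes}, the inequality
\eqref{eq:cone} reads $9>\frac{15}2$ on $\Sigma_1$ and $18>15$ on $\Sigma_2$.
So both pairs are klt. Repeated inversion of adjunction
\cite[Theorem~5.50]{KM} shows that the origins $(0,t)$ and $(t,0)$ of the two
slices are not in $N$.

A point with a root of type (e) is a translate of $(a_1t,b_0)$ with $a_1\ne0$,
and the closure of the $T$-orbit of this pair contains $(t,0)$. A point with a
root of type (d) is a translate of $(a_3t^3,b_1t)$. If $b_1\ne0$, the closure
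of the $T$-orbit of this pair contains $(0,t)$. Hence $N$ is contained in the
orbit of $(t^3,0)$.

Consider the slice
\begin{equation}\label{eq:sigma3}
\Sigma_3=\{A=a_0+a_1t+t^3,\ B=b_0+b_1t\},\qquad(h,u)=(3,-5).
\end{equation}
Translations and the action of $\lambda$ show that $(W,D)$ is locally a
product along $\Sigma_3$. So $(\Sigma_3,\frac12D|_{\Sigma_3})$ is klt away
from the origin. The weights of $(a_0,a_1,b_0,b_1)$ are $(15,10,6,1)$ and $D$
has weight $60$, so \eqref{eq:cone} reads $32>30$. Therefore $N$ is empty.

Next we add $\frac9{10}F$ on $U$. By Proposition~\ref{prop:orbifold}, only the
points of $E\cap F$ need attention. At such a point $0$ is a simple root of
$C$. Indeed, in case (d) the root $\tau\ne0$ has multiplicity at least five,
and in case (e) the function $A-s^5$ is linear in $t$. So the flow of
translations is transverse to $F$, and it preserves $D$. The pair is thus
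locally the product of the klt pair $(F,\frac12D|_F)$ and
$(\C,\frac9{10}[0])$, and it is klt.

Finally, $(X,\Delta)$ is locally the quotient of a slice to the $T$-action on
$(U,\frac12D+\frac9{10}F)$ by a finite group acting freely in codimension one.
Hence it is klt by \cite[Proposition~5.20]{KM}.
\end{proof}

\begin{lemma}\label{lem:c2}
When intersected with the square of an ample class,
$\widetilde c_2(X,\Delta)$ equals
\begin{multline*}
c_2(X)+\frac12(K_X+D)\cdot D+\frac9{10}(K_X+F)\cdot F\\
-\frac34Z_1-\frac43Z_2-\frac{12}5Z_4+\frac9{20}Z'+\frac{81}{200}Z''.
\end{multline*}
\end{lemma}

\begin{proof}
Let $S$ be the intersection of two general members of a very ample linear
system $|H|$ on $X$. It avoids $E$ and the other strata of codimension at
least three, and it is transverse to the remaining strata. The surface
$\{B=0\}$ is not contained in $D\cup F$. So the singular points of $S$ do not
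lie on the curves $D_S=D\cap S$ and $F_S=F\cap S$.

Both $S\subset X$ and $(S,\Delta|_S)\subset(X,\Delta)$ are suborbifolds with
normal bundle $\mathcal O(H)^{\oplus2}$. By the orbifold Gauss--Bonnet theorem
\cite{Satake} and the Whitney formula,
\[
\bigl(\widetilde c_2(X,\Delta)-c_2(X)\bigr)\cdot S
=e_{\mathrm{orb}}(S,\Delta|_S)-e_{\mathrm{orb}}(S)-2H\cdot\Delta\cdot S.
\]
Let $R$ run over the two curves $D_S$ and $F_S$, with coefficients
$d_R=\frac12$ and $\frac9{10}$. Let $p$ run over the singular points of
$D_S\cup F_S$, and let $G_p$ be the local group at $p$. Then
\[
e_{\mathrm{orb}}(S,\Delta|_S)-e_{\mathrm{orb}}(S)
=-\sum_Rd_R\,e(R)+\sum_p\Bigl(\sum_{R\ni p}d_R-1+\frac1{|G_p|}\Bigr).
\]
By adjunction, $-e(R)=(K_X+2H+R)\cdot R-\sum_p\mu_p(R)$, where $\mu_p$ is the
Milnor number and the product is taken on $S$. The terms with $H$ cancel, and
the point $p$ contributes
\[
\varepsilon_p=\sum_{R\ni p}d_R\bigl(1-\mu_p(R)\bigr)-1+\frac1{|G_p|}.
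\]
The local groups are given by the proof of Proposition~\ref{prop:orbifold}:
\[
\begin{array}{c|ccccc}
p\in & Z_1 & Z_2 & Z_4 & Z' & Z''\\ \hline
\mu_p(D_S) & 1 & 2 & 4 & 0 & 0\\
|G_p| & 4 & 6 & 10 & 20 & 200\\
\varepsilon_p & -3/4 & -4/3 & -12/5 & 9/20 & 81/200
\end{array}
\]
This gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chern}]
We now work on $X$, where $h^2=0$ and $F=10h$. By \eqref{eq:chernX} and
Proposition~\ref{prop:classes},
\[
K_X+\Delta=-24h-7u+\tfrac12(45h+15u)+9h=\tfrac12(15h+u).
\]
This lies in the interior of the cone spanned by $h$ and $5h+u$, so it is
ample. By \eqref{eq:DF} we have $Z''=10hu$ and $Z'=130hu$. The coefficients of
the eight terms in Lemma~\ref{lem:c2} are the following exact decimals.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|rr}
 & u^2 & hu\\ \hline
c_2(X) & 17 & 136\\
\frac12(K_X+D)\cdot D & 60 & 337.5\\
\frac9{10}(K_X+F)\cdot F & 0 & -63\\
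-\frac34Z_1 & -22.5 & -161.25\\
-\frac43Z_2 & -40 & -220\\
-\frac{12}5Z_4 & -14.4 & -88.8\\
\frac9{20}Z' & 0 & 58.5\\
\frac{81}{200}Z'' & 0 & 4.05\\ \hline
\text{sum} & 0.1 & 3
\end{array}
\]
Ten times the sum is $u^2+30hu=(15h+u)^2=4(K_X+\Delta)^2$. Intersecting with
$(K_X+\Delta)^2$ gives the asserted equality.
\end{proof}

\section{Two numerical checks}\label{sec:remarks}

We record two observations which are not used in the proofs.

\subsection{The group $H_4$}

The weights on the slice $\Sigma_3$ of \eqref{eq:sigma3} are half the degrees
$2,12,20,30$ of the reflection group $H_4$. This slice played no part in
Proposition~\ref{prop:classes}. At $(h,u)=(6,-10)$, the classes
$D,Z_1,Z_2,Z_4$ take the values
\[
2\cdot60,\qquad4\cdot450,\qquad6\cdot200,\qquad10\cdot72.
\]
This agrees with the discriminant of $H_4$, whose arrangement has $60$ mirrors
and $450$, $200$, $72$ flats of types $A_1\times A_1$, $A_2$, $I_2(5)$.

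\subsection{The covolume}

On $X$ we have $hu^3=\frac1{60}$ and $6u^4+67hu^3=0$. So
$(K_X+\Delta)^4=\frac{293}{5760}$, and by Hirzebruch proportionality the
orbifold Euler number of $\BB^4/\Gamma$ is
\[
\frac{(K_X+\Delta)^4}{125}=\frac{293}{720000}
=\frac5{2^8}\cdot\frac1{30}\cdot\frac45\cdot\frac1{60}\cdot\frac{1172}{25}.
\]
The last four factors are $\zeta_k(-1)$, $L(-2)$, $\zeta_k(-3)$, $L(-4)$,
where $k=\Q(\sqrt5)$ and $L$ is the $L$-function of the quadratic extension
$\Q(e^{2\pi i/5})/k$. These are the values which enter Prasad's volume
formula~\cite{Prasad} for a unitary group in five variables over this
extension. We therefore expect $\Gamma$ to be the projective unitary group of
a Hermitian lattice over $\Z[e^{2\pi i/5}]$, but we have not proved this.

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix
by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013),
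1045--1087.

\bibitem{ABCKT} J.~Amor\'os, M.~Burger, K.~Corlette, D.~Kotschick and
D.~Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, Math.
Surveys Monogr. 44, Amer. Math. Soc., 1996.

\bibitem{BHH} G.~Barthel, F.~Hirzebruch and T.~H\"ofer,
\emph{Geradenkonfigurationen und Algebraische Fl\"achen}, Vieweg, 1987.

\bibitem{CGG} B.~Claudon, P.~Graf and H.~Guenancia, \emph{Equality in the
Miyaoka--Yau inequality and uniformization of non-positively curved klt
pairs}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024), no.~S1, 55--81.

\bibitem{CHL} W.~Couwenberg, G.~Heckman and E.~Looijenga, \emph{Geometric
structures on the complement of a projective arrangement}, Publ. Math. IH\'ES
\textbf{101} (2005), 69--161.

\bibitem{CLS} D.~Cox, J.~Little and H.~Schenck, \emph{Toric varieties}, Grad.
Stud. Math. 124, Amer. Math. Soc., 2011.

\bibitem{DM} P.~Deligne and G.~D.~Mostow, \emph{Commensurabilities among
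lattices in $\PU(1,n)$}, Ann. of Math. Stud. 132, Princeton Univ. Press, 1993.

\bibitem{Deraux-forgetful} M.~Deraux, \emph{Forgetful maps between
Deligne--Mostow ball quotients}, Geom. Dedicata \textbf{150} (2011), 377--389.

\bibitem{Deraux-abelian} M.~Deraux, \emph{Non-arithmetic ball quotients from a
configuration of elliptic curves in an Abelian surface}, Comment. Math. Helv.
\textbf{93} (2018), 533--554.

\bibitem{EG} D.~Edidin and W.~Graham, \emph{Equivariant intersection theory},
Invent. Math. \textbf{131} (1998), 595--634.

\bibitem{HL} G.~Heckman and E.~Looijenga, \emph{The moduli space of rational
elliptic surfaces}, Algebraic geometry 2000, Azumino, Adv. Stud. Pure Math.
36, 2002, 185--248.

\bibitem{Hirzebruch} F.~Hirzebruch, \emph{Arrangements of lines and algebraic
surfaces}, Arithmetic and geometry II, Progr. Math. 36, Birkh\"auser, 1983,
113--140.

\bibitem{Kazhdan} D.~Kazhdan, \emph{Some applications of the Weil
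representation}, J. Analyse Math. \textbf{32} (1977), 235--248.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic
varieties}, Cambridge Tracts in Math. 134, Cambridge Univ. Press, 1998.

\bibitem{Koziarz-Mok} V.~Koziarz and N.~Mok, \emph{Nonexistence of holomorphic
submersions between complex unit balls equivariant with respect to a lattice
and generalizations}, Amer. J. Math. \textbf{132} (2010), 1347--1363.

\bibitem{Livne} R.~Livn\'e, \emph{On certain covers of the universal elliptic
curve}, Ph.D. thesis, Harvard University, 1981.

\bibitem{Lubotzky} A.~Lubotzky, \emph{Free quotients and the first Betti
number of some hyperbolic manifolds}, Transform. Groups \textbf{1} (1996),
71--82.

\bibitem{Prasad} G.~Prasad, \emph{Volumes of $S$-arithmetic quotients of
semi-simple groups}, Publ. Math. IH\'ES \textbf{69} (1989), 91--117.

\bibitem{Satake} I.~Satake, \emph{The Gauss--Bonnet theorem for
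$V$-manifolds}, J. Math. Soc. Japan \textbf{9} (1957), 464--492.

\bibitem{Shcherbak} O.~P.~Shcherbak, \emph{Wavefronts and reflection groups},
Russian Math. Surveys \textbf{43} (1988), no.~3, 149--194.

\end{thebibliography}

\end{document}
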